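\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\orb}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\Fs}{\mathcal F^s}
\newcommand{\Fu}{\mathcal F^u}
\newcommand{\Es}{\mathcal E^s}
\newcommand{\Eu}{\mathcal E^u}
\DeclareMathOperator{\Stab}{Stab}

\title{Anosov flows with many periodic orbits in common}
\author{Claude}
\date{Autonomous unpublished manuscript}

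\begin{document}

\begin{abstract}
Barthelm\'e, Fenley and Mann proved that two transitive Anosov flows on a closed $3$-manifold have the same free homotopy classes of periodic orbits exactly when they differ by periodic Seifert flips. We show that the same conclusion holds as soon as every periodic orbit of one flow is freely homotopic to a periodic orbit of the other. A positive proportion of the orbits even suffices, provided that orbits with nonorientable stable or unstable bundle are not counted. For pseudo-Anosov flows this fails: we construct a transitive pseudo-Anosov flow whose free homotopy data is strictly contained in that of an Anosov flow.
\end{abstract}

\maketitle

\section{Introduction}

How many periodic orbits does one need to know in order to recognize an Anosov flow on a closed $3$-manifold $M$? We consider flows up to \emph{isotopy equivalence}, that is, up to a homeomorphism isotopic to the identity that takes orbits to orbits, possibly reversing their direction. A basic invariant is the \emph{free homotopy data}
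\[
\cP(\phi)=\{g\in\pi_1(M): g\text{ is freely homotopic to a nonzero multiple of a periodic orbit of }\phi\}.
\]
It determines $\R$-covered flows, by Barthelm\'e--Mann \cite{BM24}, and it determines transitive pseudo-Anosov flows up to finitely many signs, by Barthelm\'e--Frankel--Mann \cite{BFrM}. Barthelm\'e, Fenley and Mann identified these signs with a surgery, the \emph{periodic Seifert flip}, which reverses the vertical orbits in certain Seifert pieces of $M$.

\begin{theorem*}[{\cite[Theorem 1.1]{BFeM}}]
Let $\phi$ and $\psi$ be Anosov flows on a closed $3$-manifold, with $\phi$ transitive. Then $\cP(\phi)=\cP(\psi)$ if and only if $\psi$ is transitive and, up to isotopy equivalence, is obtained from $\phi$ by periodic Seifert flips on a possibly empty set of scalloped periodic Seifert pieces.
\end{theorem*}

The hypothesis here concerns all orbits of both flows. We replace it by a hypothesis on some orbits of one flow. Let $G_\psi\subset\pi_1(M)$ be the subgroup of loops along which the stable and unstable bundles of $\psi$ are both orientable. Call a periodic orbit of $\phi$ \emph{shared with $\psi$} if its class lies in $\cP(\psi)\cap G_\psi$. When the bundles of $\psi$ are orientable, this just says that its class lies in $\cP(\psi)$.

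\begin{theorem}[Classifying Anosov flows by some of their periodic orbits]\label{thm:main}
Let $\phi$ and $\psi$ be smooth Anosov flows on a closed $3$-manifold $M$, with $\phi$ transitive. The following are equivalent.
\begin{enumerate}
\item A positive proportion of the periodic orbits of $\phi$ are shared with $\psi$:
\[
\limsup_{T\to\infty}\frac{\#\{\text{orbits of $\phi$ of period $\le T$ shared with $\psi$}\}}{\#\{\text{orbits of $\phi$ of period $\le T$}\}}>0 .
\]
\item $\cP(\phi)\subset\cP(\psi)$.
\item $\cP(\phi)=\cP(\psi)$.
\item $\psi$ is transitive and, up to isotopy equivalence, is obtained from $\phi$ by periodic Seifert flips on a possibly empty set of scalloped periodic Seifert pieces.
\end{enumerate}
\end{theorem}

The equivalence of (3) and (4) is the theorem quoted above, which we use and do not reprove. Our contribution is that (1), and hence (2), implies (3). Thus the free homotopy data of a transitive Anosov flow is maximal among that of all Anosov flows on $M$, and two such flows that are not flips of each other share almost no orbits. Example \ref{ex:twist} shows that $G_\psi$ cannot be omitted from (1), and that the proportion of shared orbits may tend to zero as slowly as $T^{-1/2}$.

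The only earlier one-sided result we know of is due to Fenley and Potrie \cite[Proposition 7.2]{FP}. They prove that an inclusion of free homotopy data gives an orbit equivalence between regulating pseudo-Anosov flows on a hyperbolic manifold, where distinct orbits are never freely homotopic. The recent gluing and finiteness theorems \cite{BP,BC,GL} rely on equality of the data. Barthelm\'e, Mann, Paulet and Zalloum \cite{BMPZ} show that $\cP(\psi)$ is negligible in the word metrics of $\pi_1(M)$ when $\psi$ is not $\R$-covered. Theorem \ref{thm:main} instead measures $\cP(\psi)$ along the orbits of a second flow, and includes the $\R$-covered case.

\subsection{Pseudo-Anosov and non-transitive flows}
Transitivity of $\phi$ is needed, since \cite{BFrM} gives inequivalent non-transitive flows with the same data. The absence of singular orbits is needed too, although the criterion of \cite{BFrM} allows them.

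\begin{theorem}[A strict inclusion]\label{thm:example}
There is a graph manifold carrying a transitive pseudo-Anosov flow $\phi$, with a single singular orbit, and a transitive Anosov flow $\psi$ such that $\cP(\phi)\subsetneq\cP(\psi)$.
\end{theorem}

We do not classify the inclusions that can occur between flows with singular orbits.

\subsection*{Outline}
Section \ref{sec:background} collects background. In Section \ref{sec:count} we use quasimorphisms to show that, under (1), no periodic element of $\phi$ acts loxodromically on the orbit space of $\psi$. Section \ref{sec:match} deduces that there is an equivariant map $H$ from a dense subset of one orbit space to the other, and Section \ref{sec:shadow} shows that $H$ moves orbits a bounded distance. Because of flips, $H$ can be discontinuous. In Section \ref{sec:jumps} we show that every discontinuity resembles that of a flip, and in particular leaves no gap in the image. Theorem \ref{thm:main} follows in Section \ref{sec:proof}, and Section \ref{sec:examples} contains the examples.

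\section{Orbits in $\wt M$ and their counterparts in the orbit space}\label{sec:background}

Write $G=\pi_1(M)$. The orbit space $\orb=\orb_\phi$ of the lift of an Anosov flow $\phi$ to $\wt M$ is a plane, with $G$-invariant transverse foliations $\Fs$ and $\Fu$ \cite{Bar95a,Fen94}. We regard its points also as orbits in $\wt M$. The set $\cP(\phi)$ consists of the nontrivial elements with a fixed point in $\orb$.

In this section we assume that $\phi$ is not orbit equivalent to a suspension, and that $G$ preserves orientations of both foliations. The second assumption always holds in a finite cover. Every statement has a counterpart with stable and unstable exchanged and time reversed, which we use without comment.

\subsection{Structures in the orbit space}
A \emph{lozenge} is an open product-foliated rectangle with two opposite vertices in $\orb$, its \emph{corners}, and the other two at infinity. Its four \emph{sides} are rays, which make \emph{perfect fits} at the missing vertices. A \emph{line} of lozenges is a sequence of distinct lozenges in which consecutive ones always share a stable side, or always share an unstable side.

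\begin{proposition}[{\cite{Bar95b,Fen95,Fen98}; see also \cite{BM25}}]\label{prop:facts}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The stabilizer of a leaf is trivial or infinite cyclic. If $g\ne1$ preserves a leaf, it fixes exactly one point $y$ of it. We call $g$ \emph{positive} at $y$ if it translates the orbit $y$ forward. It then expands $\Fs(y)$ and contracts $\Fu(y)$.
\item The fixed points of $g\neq 1$ form a closed discrete set. They are the vertices of a tree $\cT(g)$ whose edges, the \emph{$g$-lozenges}, are all the lozenges with a corner fixed by $g$. The element $g$ is positive at exactly one corner of each. If a leaf crosses two $g$-invariant leaves, then the path joining their fixed points is a line, whose lozenges and their sides cover the segment between the crossings.
\item Non-separated leaves have the same nontrivial stabilizer, and there are finitely many such leaves modulo $G$. An element $g\neq1$ preserves such a leaf if and only if two $g$-lozenges share a side. We then call $g$ \emph{branching}.
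\item There is no embedded $[0,1]\times[0,\infty)$ whose horizontals are segments of one foliation and whose verticals are rays of the other.
\item If a monotone family of leaves converges to infinitely many leaves, these form one side of a \emph{scalloped region} $U$ through which the family eventually passes. This is an open product region, and its complement is a disjoint union of closed half-planes bounded by four bi-infinite families of non-separated leaves. Its stabilizer is isomorphic to $\Z^2$ and acts freely, properly and cocompactly on $U$. Those of its nontrivial elements that have a fixed point in $\orb$ are branching.
\end{enumerate}
\end{proposition}

By (a), a $g$-invariant leaf never passes through a $g$-lozenge.

\begin{proposition}[{\cite{Fen12}, \cite[Section 3]{BFrM}, \cite{Bon}; see also \cite{BM25}}]\label{prop:circle}
The action of $G$ extends to a compactification of $\orb$ by a circle $\partial\orb$, in which every ray has an endpoint. Two rays have the same endpoint only if they are joined by a sequence of perfect fits. If $g\in\cP(\phi)$, its fixed set in $\partial\orb$ is the closure of the set of endpoints of $g$-invariant leaves. These endpoints are sinks for the leaves that $g$ expands, and sources for the others. If $\phi$ is not $\R$-covered, the action on $\partial\orb$ is minimal. If it is $\R$-covered, then $\orb$ is a diagonal strip in $\R^2$, whose two ends are fixed by $G$.
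\end{proposition}

\begin{lemma}\label{lem:roots}
If $g^n\neq 1$, then $g$ and $g^n$ have the same fixed points. In particular all fixed points of $g$ have the same stabilizer. Without the orientability assumption, it is still true that $g\in\cP(\phi)$ if and only if $g^n\in\cP(\phi)$.
\end{lemma}

\begin{proof}
If $g^n$ has a fixed point, then $g$ acts on $\cT(g^{2n})$ with finite order. It preserves the set of vertices where $g^{2n}$ is positive, so it inverts no edge and therefore fixes a vertex. If $g$ preserves orientations, it fixes each edge at a fixed vertex, and so the whole tree.
\end{proof}

The next lemma is a variant of the non-corner criterion \cite[Lemma 2.29]{BFrM}.

\begin{lemma}\label{lem:protected}
Suppose a leaf crosses a finite line of $c$-lozenges along an open segment $\sigma$, and $t\in\sigma$ lies on a side shared by two of them. If $t$ belongs to a $c'$-lozenge $L$, for any $c'\neq1$, then $\overline\sigma\subset L$.
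\end{lemma}

\begin{proof}
Say $\sigma$ is stable. The shared side is a ray $\rho$ of $\Fu(\beta)$ for a corner $\beta$. Every stable leaf crossing $\rho\setminus\{\beta\}$ crosses all unstable leaves through $\overline\sigma$. The leaf $\Fu(\beta)$ crosses the two stable leaves $b,b'$ bounding $L$, with $b'$ further out along $\rho$. If $b$ also crosses $\rho\setminus\{\beta\}$, then the unstable leaves through $\overline\sigma$ cross both $b$ and $b'$, so they pass through $L$ and we are done. We cannot have $\beta\in b$, as $c'$ would then preserve $\Fu(\beta)$.

The remaining case is $\beta\in L$. Then $\Fs(\beta)$ crosses both unstable sides of $L$. Both rays of $\Fs(\beta)$ are sides of lozenges adjacent to $\rho$, so every unstable leaf crossing $\Fs(\beta)$ crosses $b'$. But one unstable side of $L$ makes a perfect fit with $b'$, a contradiction.
\end{proof}

\subsection{Rays at bounded distance}

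\begin{lemma}\label{lem:track}
Let $c\neq1$ and $z\in\orb$. Then $c$ preserves $\Fs(z)$ if and only if the orbit $z$ returns, at arbitrarily large positive times, to some fixed bounded neighborhood of a $\langle c\rangle$-orbit in $\wt M$.
\end{lemma}

\begin{proof}
The forward implication is clear. Conversely, choose times $t_n\to\infty$ at which the image of $z$ in $\wt M/\langle c\rangle$ is very close to a given point. By the closing lemma, for large $n$ the segment $z([t_1,t_n])$ is closely shadowed by an orbit fixed by $c$. Only finitely many such orbits pass near $z(t_1)$. So one of them shadows the whole forward ray, and $z$ lies on its stable leaf.
\end{proof}

\begin{lemma}\label{lem:parallel}
Let $p\ne q$ lie on the same unstable leaf, and suppose that their forward rays are at finite Hausdorff distance. Then some $c\ne1$ preserves both $\Fs(p)$ and $\Fs(q)$.
\end{lemma}

\begin{proof}
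Choose points $p_n$, $q_n$ going forward to infinity on the two orbits at bounded distance, and $g_n\in G$ such that $g_np_n$ and $g_nq_n$ converge. Let $w,w'$ be the unstable leaves of the limits. The orbits $p$ and $q$ diverge within their common leaf, so $w\neq w'$. Thus $w$ and $w'$ are non-separated.

For large $n$, the leaf $g_n^{-1}w$ crosses $\Fs(p)$ and $g_n^{-1}w'$ crosses $\Fs(q)$. Hence $g_n^{-1}w$ meets $\Fs(p)$ at an endpoint of the interval of unstable leaves crossing both $\Fs(p)$ and $\Fs(q)$. There are at most two such endpoints, so $g_n^{-1}w$ is constant along a subsequence. Apply Lemma \ref{lem:track} to a generator of its stabilizer.
\end{proof}

\section{Counting shared orbits}\label{sec:count}

In this section neither $\phi$ nor $\psi$ is a suspension, and $\phi$ is transitive. We make no orientability assumption on $M$ or the flows. Section \ref{sec:background} applies to the action of $G_\psi$ on $\orb_\psi$. A \emph{half-plane} is a component of the complement of a leaf.

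\begin{definition}
An element of $G_\psi$ is \emph{loxodromic} if it has a power $w$ for which there is a half-plane $D\subset\orb_\psi$ with $w\overline D\subset D$, such that no leaf meets both $\partial D$ and $w\partial D$.
\end{definition}

Such elements are loxodromic on the quasi-tree of \cite{BMPZ}, which explains the name. The following lemma adapts the counting quasimorphisms of Brooks \cite{Bro} and Bestvina--Fujiwara \cite{BeF}.

\begin{lemma}\label{lem:qm}
For each loxodromic element there is a homogeneous quasimorphism $f\colon G_\psi\to\R$ that is nonzero on it and vanishes on $\cP(\psi)\cap G_\psi$.
\end{lemma}

\begin{proof}
Take $w$ and $D$ as in the definition, say with $\partial D$ stable. For $x,y\in\orb_\psi$, the set $\cD(x,y)$ of stable half-planes containing $y$ but not $x$ is totally ordered by inclusion. Let $c(x,y)$ be the largest $n$ for which $\cD(x,y)$ contains a chain
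\[
g_1D\supset g_1wD\supset g_2D\supset g_2wD\supset\dots\supset g_nwD,\qquad g_i\in G_\psi .
\]
This is finite: $x$ and $y$ are joined by finitely many leaf segments, and no single segment crosses a translate of $\overline D\setminus wD$.

A third point $z$ splits $\cD(x,y)$ into two intervals, one contained in $\cD(x,z)$ and the other in $\cD(z,y)$. The counts for these two intervals add up to $c(x,y)$ with error at most $1$. Doing this for all six ordered pairs shows that $F(x,y)=c(x,y)-c(y,x)$ satisfies $|F(x,y)+F(y,z)-F(x,z)|\le3$. So $g\mapsto F(x,gx)$ is a quasimorphism. Its homogenization $f$ does not depend on $x$, and therefore vanishes on elements with a fixed point.

Take $x\in\partial D$. Then $c(x,w^nx)\ge n-1$, so it suffices to show that $c(w^nx,x)=0$. Let $X$ be the set of leaves that separate $w^{-j}\partial D$ from $w^j\partial D$ for some $j$. It is linearly ordered, and its order is Dedekind complete because each closed subinterval is a finite union of closed intervals of the leaf space. If $c(w^nx,x)>0$, some $g\in G_\psi$ maps $[\partial D,w\partial D]$ onto an interval of $X$, reversing the order. After multiplying $g$ by a power of $w$, we have $g\partial D\in(\partial D,w\partial D]$. By completeness, $g$ either fixes a leaf of $X$ and exchanges its sides, or exchanges two consecutive leaves of $X$. The first contradicts $g\in G_\psi$, and the second contradicts Lemma \ref{lem:roots}.
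\end{proof}

A Markov partition codes $\phi$ by a strongly connected finite graph \cite{Bow73}. Label its edges by elements of $G$, so that the product $g_p$ along a closed path $p$ represents the corresponding periodic orbit. Every periodic orbit has a multiple coded by a closed path. Let $|p|$ be the maximal flow time along a path $p$, which is additive up to a bounded error, and let $h$ be the topological entropy. We use the following standard estimates \cite{Bow72,PP}.
\begin{enumerate}[label=(M\arabic*)]
\item The number of periodic orbits of period at most $T$ is comparable to $e^{hT}/T$.
\item The number of paths with $|p|\le T$ is $O(e^{hT})$.
\item There is $c_0>0$ with the following property. For each path $p$, every periodic orbit outside a set of density zero is coded by a primitive closed path in which $p$ occurs at least $c_0e^{-h|p|}\tau$ times, where $\tau$ is the period.
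\end{enumerate}
The last estimate combines the Gibbs property of the measure of maximal entropy with the equidistribution of periodic orbits. Since this measure is ergodic, equidistribution on average implies equidistribution outside a set of density zero.

\begin{proposition}\label{prop:count}
Assume condition (1) of Theorem \ref{thm:main}. Then no element of $\cP(\phi)\cap G_\psi$ is loxodromic. Moreover, some element of $\cP(\phi)\cap\cP(\psi)\cap G_\psi$ is not branching for $\psi$.
\end{proposition}

\begin{proof}
Suppose that $g_p$ is loxodromic for a closed path $p$, and let $f$ be given by Lemma \ref{lem:qm}. Let $b$ be a closed path with $g_b\in\cP(\psi)\cap G_\psi$. Choose paths $q,q'$ from the base vertex of $p$ to that of $b$ and back. Since $G_\psi$ contains all squares, we may arrange that $g_qg_{q'}\in G_\psi$. Given $m$, set
\[
w_i=p^{Ni}\,q\,b^{n_i}\,q',\qquad i=1,\dots,m .
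\]
Then $f(g_{w_i})=Nif(g_p)+O(1)$, uniformly in $i$, $N$ and $n_i$. Fix $N$ large. Then for each closed path $v$ at the same vertex, at most one $i$ satisfies $g_{w_i}g_v\in\cP(\psi)\cap G_\psi$. Now choose the $n_i$ so that all the lengths $|w_i|$ equal a common number $L$, up to an error independent of $m$.

By (1) and (M1), there are $\delta>0$ and arbitrarily large $T$ for which at least $\delta e^{hT}/T$ shared orbits have period in $[T/2,T]$. By (M3), for large such $T$, at least half of them contain each $w_i$ at least $c_1e^{-hL}T$ times, with $c_1$ independent of $m$. Deleting an occurrence of $w_i$ leaves a path $v$ with $|v|\le T-L+O(1)$. This path determines $i$, and hence the orbit and the occurrence. So (M2) gives
\[
\frac{\delta e^{hT}}{2T}\cdot m\cdot c_1e^{-hL}T\le Ce^{h(T-L)},
\]
with $C$ independent of $m$. This is false for large $m$.

For the second statement, recall that the branching elements are conjugate to powers of finitely many elements $c$. By Lemma \ref{lem:roots}, if the class of a simple orbit of $\phi$ is $c^j$, then $|j|\le2$. Each free homotopy class contains $O(T)$ orbits of period at most $T$ \cite{BF17}. So the shared orbits with branching class have density zero.
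\end{proof}

\section{Matching the leaves of the two flows}\label{sec:match}

In Sections \ref{sec:match}--\ref{sec:jumps} we keep the hypotheses of Proposition \ref{prop:count}. We pass to a finite cover in which all four foliations are oriented, and call its fundamental group $G$. The lift of $\phi$ is still transitive. Fix $x\in\orb_\phi$ with stabilizer $\langle a\rangle$, where $a$ is positive at $x$, lies in $\cP(\psi)$, and is not branching for $\psi$. By Lemma \ref{lem:roots}, the fixed points of $a$ in $\orb_\psi$ also have stabilizer $\langle a\rangle$. Let
\[
\cN=\{k\in G:\Fs(kx)\cap\Fu(x)\neq\emptyset\}.
\]
If $k,k'\in\cN$ and $n$ is large, then $ka^nk'\in\cN$, and $a^nk\in\cP(\phi)$ by the closing lemma. The translates of $\Fs(x)$ and of $\Fu(x)$ are dense, so any two of them are joined by a sequence of crossing translates. Hence $\cN$ generates $G$.

\begin{proposition}\label{prop:match}
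After possibly reversing the direction of $\psi$, there is $x'\in\orb_\psi$, fixed by $a$ and at which $a$ is positive, such that $\Fs(kx')$ meets $\Fu(x')$ for every $k\in\cN$.
\end{proposition}

The idea of detecting intersections of leaves through products with large powers comes from \cite{BFrM}. Here we must choose $x'$ among possibly infinitely many fixed points, using information in one direction only.

\subsection*{Set-up}
Since $a$ is not branching, its tree in $\orb_\psi$ is a path, with vertices $x_i$ indexed by an interval $I\subset\Z$. Let $A_i$ and $B_i$ be the leaves through $x_i$ that $a$ expands and contracts, respectively. As $i$ varies, each of these sequences alternates between the two foliations. Choose the orientations so that $x_{i+1}$ is on the positive side of both leaves of $x_i$. Then $A_{i+1}$ separates $A_i$ from $A_{i+2}$, so no leaf crosses two of the $A_i$. The same holds for the $B_i$.

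Let $\xi_{i-1/2}$ and $\xi_{i+1/2}$ be the negative and positive endpoints of $A_i$. These are the sinks of $a$, and the leaves $B_j$ separate their basins. The only leaves ending at a sink or a source are the $A_i$ and $B_i$. If $I$ is infinite, the path converges to a point of $\partial\orb_\psi$ in each infinite direction. Let $\Omega$ be the set of these limit points, and let $K$ be the compact, linearly ordered set consisting of the sinks and $\Omega$.

If $k\in\cN\setminus\langle a\rangle$, then \emph{neither $k$ nor $k^{-1}$ takes a sink or source to a fixed point of $a$.} Otherwise $k^{\mp1}ak^{\pm1}$ would fix a sink or source, hence a leaf ending there, and so would lie in $\langle a\rangle$. Then $a$ would preserve $\Fs(kx)$ and fix the point $\Fs(kx)\cap\Fu(x)$. This point would be $x$, giving $k\in\langle a\rangle$.

For $k\in\cN$ we may therefore define a continuous map
\[
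\kappa_k\colon K\to K,\qquad \kappa_k(\xi)=\lim_{n\to\infty}a^nk\xi .
\]
It takes sinks to sinks. For each $\xi\in K$ we have
\begin{equation}\label{eq:compose}
\kappa_{ka^nk'}(\xi)=\kappa_k\kappa_{k'}(\xi)\quad\text{for all large }n.
\end{equation}

If $kA_i$ crosses $B_j$, it does so in the positive direction, so $\kappa_k(\xi_{i\pm1/2})=\xi_{j\pm1/2}$. If $kA_i$ crosses no $B_j$, then $\kappa_k$ identifies $\xi_{i-1/2}$ with $\xi_{i+1/2}$. Thus $\kappa_k$ is nondecreasing, and the relation ``$kA_i$ crosses $B_j$'' is an increasing partial bijection $i\mapsto j$ whose image is an interval. The same argument for $k^{-1}$ and $a^{-1}$ shows that its domain $J_k$ is an interval. So it is a translation $i\mapsto i+d_k$ on $J_k$. The shift $d_k$ is even, because crossing leaves belong to different foliations.

\begin{lemma}\label{lem:nonconstant}
No composition of maps $\kappa_k$, $k\in\cN$, is constant.
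\end{lemma}

\begin{proof}
By \eqref{eq:compose} at the two extreme points of $K$, and monotonicity, it is enough to treat a single $\kappa_k$. Suppose it is constant, with value $\xi$. Let $Z$ be the closed arc complementary to the basin of $\xi$. Then $k^{-1}Z$ misses $K$, so it lies in the repelling basin of a source $\eta$. Put $\zeta=k^{-1}\eta$, which is not fixed by $a$, and put $g_n=(a^nk)^2$.

The maps $k^{-1}a^{-n}$ send any compact subset of $\partial\orb_\psi\setminus\{\xi\}$ into arbitrarily small neighborhoods of $k^{-1}Z$. So $g_n^{-1}\to\zeta$ uniformly on compact sets avoiding $\xi$. It follows that $g_n\to\xi$ uniformly on compact sets avoiding $\zeta$.

We claim that each foliation has a leaf separating $\xi$ from $\zeta$. Let $A_i$ end at $\xi$. Take a leaf crossing $B_i$ on the same side of $A_i$ as $\zeta$. Under large powers of $a$ its endpoints approach those of $A_i$, so it comes to separate $\xi$ from $\zeta$. If $A_{i\pm1}$ also ends at $\xi$, the same argument treats the other foliation. If not, the basin of $\xi$ is a whole side of $B_i$. We then use the images under large powers of $a$ of a leaf crossing $A_i$ on that side.

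Let $m$ and $v$ be such leaves, stable and unstable respectively, and let $D$ be the side of $m$ containing $\xi$. For large $n$ we have $g_n\overline D\subset D$, and $v$ separates $g_n^{-1}m$ from $g_nm$. No leaf can meet both of these. So $a^nk\in\cP(\phi)$ is loxodromic, contradicting Proposition \ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:match}]
By Lemma \ref{lem:nonconstant}, each $J_k$ is nonempty. We first show that $d=d_k$ is zero. Suppose that $d\ge2$, the case $d\le-2$ being symmetric. If $J_k$ is finite, a power of $\kappa_k$ is constant, which is excluded. Otherwise choose $i$ with $i,i+d\in J_k$. For $g=a^nk$ with $n$ large, $gA_i$ is close to $A_{i+d}$, so $g^2A_i$ crosses $B_{i+2d}$. Hence $g^2$ maps the closed positive side of $A_i$ into the positive side of $A_{i+2}$. No leaf crosses both $A_i$ and $A_{i+2}$, so $g$ is loxodromic, a contradiction.

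Thus $\kappa_k$ is the retraction of $K$ onto the interval spanned by the endpoints of the $A_i$, $i\in J_k$. If two of the intervals $J_k$ were disjoint, the composition of the two retractions would be constant. So they intersect pairwise, and they have a common point unless they are all unbounded in the same direction. In that case every $k\in\cN$ fixes the corresponding point of $\Omega$, and so does $G$. By Proposition \ref{prop:circle}, $\orb_\psi$ is then a strip, $\Omega$ consists of its two ends, and $G$ fixes both. Hence $J_k=I$ for all $k$.

In all cases some $i$ belongs to every $J_k$. Set $x'=x_i$, and direct $\psi$ so that $A_i$ is stable.
\end{proof}

Let $\Es$ and $\Eu$ be the sets of translates of $\Fs(x)$ and $\Fu(x)$, and let $E\subset\orb_\phi$ be the dense set of their intersection points. Define
\[
H(\Fs(kx))=\Fs(kx'),\qquad H(\Fu(kx))=\Fu(kx').
\]
This map is well defined, injective and equivariant. By Proposition \ref{prop:match} it takes crossing leaves to crossing leaves. It therefore induces an equivariant map
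\[
H\colon E\to\orb_\psi,\qquad H(\ell\cap u)=H(\ell)\cap H(u).
\]

\section{Shadowing}\label{sec:shadow}

Let $W\subset\orb_\phi$ be a rectangle or a lozenge. The images under $H$ of the leaves of $\Es$ meeting $W$ all cross a common leaf. Let $T^s(W)$ be the smallest interval of stable leaves containing them, and define $T^u(W)$ in the same way. Every leaf of $T^s(W)$ crosses every leaf of $T^u(W)$. To show that $H$ is locally bounded, we study how this product region can reach infinity.

\subsection{Scalloped regions}

\begin{lemma}\label{lem:torus}
Let $U\subset\orb_\psi$ be a scalloped region, and let $p\in\orb_\phi$ be fixed by a nontrivial $g\in\Gamma=\Stab(U)$. Then some leaf of $\Es\cup\Eu$ crosses a leaf of $p$ and has image disjoint from $U$.
\end{lemma}

\begin{proof}
Since $\Gamma$ acts freely, properly and cocompactly on $U$, there is a $\Gamma$-cocompact plane $\Sigma'\subset\wt M$ that meets each orbit in $U$ exactly once and meets no other orbit of $\psi$.

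The group $\Gamma\cong\Z^2$ also acts on the tree $\cT(g)$ in $\orb_\phi$, with cyclic stabilizers, so it preserves an axis. Each lozenge of this axis is the projection of the interior of a lifted Birkhoff annulus, bounded by the two corner orbits \cite{Bar95b}. Choosing these equivariantly gives a $\Gamma$-cocompact plane $\Sigma\subset\wt M$, which projects into the union of the open lozenges of the axis and their corners. That union meets at most two quadrants of $p$, and meets the leaves of $p$ at most in $p$. So there is a closed quadrant $Q$ of $p$ such that no orbit in $Q\setminus\{p\}$ meets $\Sigma$.

Choose $u=\Fu(k_1x)$ and $\ell=\Fs(k_2x)$ crossing the two boundary rays of $Q$ away from $p$, and suppose that $H(u)$ and $H(\ell)$ both meet $U$. Form a line $\lambda\subset\wt M$ from a backward ray of $u\cap\Fs(p)$, an arc lying over $Q\setminus\{p\}$, and a forward ray of $\ell\cap\Fu(p)$. It misses $\Sigma$. On the other hand, the $\psi$-orbit $\lambda'=H(u)\cap H(\ell)$ crosses $\Sigma'$ once.

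For a base point $o$, the backward ends of both lines stay at bounded distance from $k_1a^{-n}o$, and the forward ends from $k_2a^no$, as $n\to+\infty$. No nontrivial power of a conjugate of $a$ lies in $\Gamma$, because $a$ is not branching. So $\lambda$ and $\lambda'$ project to properly homotopic proper lines in $\wt M/\Gamma$. The tori $\Sigma/\Gamma$ and $\Sigma'/\Gamma$ are homotopic. The intersection numbers modulo $2$ must therefore agree, but they are $0$ and $1$.
\end{proof}

\subsection{Local boundedness}
Lift a Markov partition of $\phi$ by rectangles \cite{Rat} to $\wt M$, and project it to $\orb_\phi$. We obtain a family of \emph{Markov rectangles}, finite modulo $G$, such that each point has a neighborhood covered by finitely many of them. Each rectangle $R$ has finitely many \emph{successors}. A stable leaf meets $R$ if and only if it meets a successor, and an unstable leaf meeting $R$ meets every successor. So $T^s(R)$ is the convex hull of the intervals $T^s(R_1)$ over the successors $R_1$, and $T^u(R)\subset T^u(R_1)$ for each of them.

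Let $Y(R)$ be the set of stable leaves $y$ of one of the following types:
\begin{enumerate}[label=(\roman*)]
\item $y\notin T^s(R)$, but $y$ is a limit of leaves of $T^s(R)$ and crosses a leaf of $T^u(R)$;
\item $y\in T^s(R)$, and the leaves of $T^u(R)$ cross $y$ in an unbounded set.
\end{enumerate}
If $R_1$ is a successor of $R$ and $y\in Y(R)$ lies in the closure of $T^s(R_1)$, then $y\in Y(R_1)$.

\begin{lemma}\label{lem:Yfinite}
The set $Y(R)$ is finite.
\end{lemma}

\begin{proof}
Suppose there are infinitely many leaves of type (i) at one end of $T^s(R)$. They lie on one side of a scalloped region $U$. Then $T^s(R)$ contains a half-line of the stable leaves through $U$, and $T^u(R)$ contains a half-line of the unstable leaves through $U$. Some successor $R_1$ has $T^s(R_1)$ cofinal with this end, and so has the same property with the same $U$. Continuing, we find two rectangles $R'$ and $gR'$ in this sequence. Then $g$ preserves $U$, and it fixes a point $p\in R'$ at which it is positive.

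Let $\ell\in\Es$ cross $\Fu(p)$. For large $j$, the leaf $g^j\ell$ crosses all unstable leaves meeting $R'$. So $g^jH(\ell)$ crosses a half-line of the unstable leaves through $U$, and this forces $H(\ell)$ to meet $U$. Likewise $H(u)$ meets $U$ for every $u\in\Eu$ crossing $\Fs(p)$. This contradicts Lemma \ref{lem:torus}.

So there are finitely many leaves of type (i), and the same holds with stable and unstable exchanged. At each end of $T^u(R)$, the leaves of $T^s(R)$ along which this end has a limit point thus form finitely many intervals. The remaining leaves contain no nondegenerate interval, by Proposition \ref{prop:facts}(d). Hence there are finitely many leaves of type (ii).
\end{proof}

\begin{lemma}\label{lem:Yperiodic}
Let $\ell_n\in\Es$ meet $R$ and converge to a leaf $m$ meeting $R$. If $H(\ell_n)\to y\in Y(R)$, then $\Stab(y)$ is nontrivial and preserves $m$.
\end{lemma}

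\begin{proof}
Choose a sequence of successors $R_1,R_2,\dots$, each met by infinitely many of the $\ell_n$. Then $m$ meets every $R_j$, and $y\in Y(R_j)$. By Lemma \ref{lem:Yfinite}, the pairs $(R_j,y)$ fall into finitely many $G$-orbits. So infinitely many $R_j$ lie in a single $\Stab(y)$-orbit. An orbit in $m\cap R$ passes through the corresponding sections in $\wt M$ at times tending to $+\infty$, and Lemma \ref{lem:track} applies.
\end{proof}

\begin{proposition}\label{prop:bounded}
The map $H$ takes bounded subsets of $E$ to bounded sets.
\end{proposition}

\begin{proof}
Call $p\in\orb_\phi$ \emph{bad} if there are $z_n=\ell_n\cap u_n\in E$ with $z_n\to p$ and $H(z_n)\to\infty$. After passing to a subsequence, all $z_n$ lie in one Markov rectangle $R$, and $H(\ell_n)$ and $H(u_n)$ are monotone in $T^s(R)$ and $T^u(R)$. Then $H(\ell_n)$ converges to some $y\in Y(R)$. Indeed, if it has a limit in $T^s(R)$, that leaf is of type (ii), since otherwise $H(z_n)$ would converge. If it has none, Proposition \ref{prop:facts}(d) provides a limit of type (i). By Lemma \ref{lem:Yperiodic}, $\Fs(p)$ has nontrivial stabilizer. The set of bad points is closed and invariant. So if it is nonempty, it contains a point $p$ fixed by some $g$, positive at $p$.

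We may assume that $z_n$ is not on a leaf of $p$. Such a leaf belongs to $\Es\cup\Eu$ only if $p=kx$. In that case, for any $\ell\in\Es$ crossing $\Fu(p)$, the leaves $g^j\ell$ converge to $\Fs(p)$ and their images converge to $\Fs(kx')$. The same holds for unstable leaves, so we can perturb $z_n$.

Take $R$ and $y$ as above, with $H(\ell_n)$ strictly increasing, say, to a point $t$ of the order completion of $T^s(R)$. We have $gT^s(R)\subset T^s(R)$. By Lemma \ref{lem:Yperiodic}, $g$ fixes $y$, and hence $t$. Write $\ell_n=g^{j_n}\hat\ell_n$, where $\hat\ell_n$ meets $R$ but not $gR$. Then $H(\hat\ell_n)<t$. The $\hat\ell_n$ do not accumulate in $R$ on a $g$-invariant leaf, so by Lemma \ref{lem:Yperiodic} their images do not accumulate on $t$. Choose $s\in T^s(R)$ with $H(\hat\ell_n)\le s<t$ for all $n$. Then $H(\ell_n)\le g^{j_n}s<t$, so the sequences $g^js$ and $H(\ell_n)$ interleave. In the same way there is $s'\in T^u(R)$ such that $g^{-j}s'$ and $H(u_n)$ interleave.

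We may replace $s'$ by any leaf between $s'$ and $g^{-1}s'$. By Proposition \ref{prop:facts}(d), we can thus assume that $s'\cap g^js$ converges to a point on some leaf $y_1$. This leaf is $y$ or is of type (i), so it is $g$-invariant. As $g^js\to y_1$, the element $g$ is positive at the fixed point $q\in y_1$. Hence $g^{-j}s'\to\Fu(q)$. We conclude that $H(\ell_n)\to\Fs(q)$ and $H(u_n)\to\Fu(q)$. So $H(z_n)\to q$, a contradiction.
\end{proof}

Write $z\sim z'$ if $(z,z')$ lies in the closure of the graph of $H$.

\begin{proposition}\label{prop:shadow}
There is $C$ such that, if $z\sim z'$, the orbits $z$ and $z'$ are at Hausdorff distance at most $C$. Their forward rays are at finite Hausdorff distance, and so are their backward rays. Consequently:
\begin{enumerate}[label=(\alph*)]
\item both projections of the relation $\sim$ are proper;
\item if $z\sim z'$, then $\Fs(z)$ and $\Fs(z')$ have the same stabilizer, and so do $\Fu(z)$ and $\Fu(z')$.
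\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:bounded} and cocompactness, there is $C_0$ such that each point of each orbit $z\in E$ is within $C_0$ of $z'=H(z)$. Choose $\tau\colon\Z\to\R$ with $d(z(n),z'(\tau(n)))\le C_0$. Orbits of both flows are uniformly properly embedded in $\wt M$, because the lifted flows are proper and $M$ is compact. So there are uniform constants $C_1$ and $N$ with
\[
|\tau(n+1)-\tau(n)|\le C_1,\qquad |\tau(n+N)-\tau(n)|>C_1 .
\]
The second difference changes by at most $2C_1$ when $n$ increases by one, so its sign is constant. The sign is positive, because the forward ends of $z$ and $z'$ both follow $ka^no$, $n\to+\infty$, where $z\in\Fs(kx)$. These uniform estimates pass to limits and give the statements about distances. Part (a) follows at once, and (b) follows from Lemma \ref{lem:track}.
\end{proof}

\section{Discontinuities of the matching}\label{sec:jumps}

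For a leaf $v\in\Eu$, let $h_v\colon v\cap E\to H(v)$ be the restriction of $H$. We identify both leaves with $\R$. All that follows applies equally to the leaves of $\Es$.

\subsection{Jumps}

\begin{lemma}\label{lem:limits}
The map $h_v$ has one-sided limits at every $z\in v$, and is continuous at the points of $E$. If the two limits at $z$ differ, call $z$ a \emph{jump} and the open interval between them a \emph{jump interval}. In that case $\Fs(z)$ is preserved by an element $g$ that is branching for $\psi$, and the jump interval is the segment in which $H(v)$ crosses a line of $g$-lozenges. Given a compact segment of $H(v)$ and $\epsilon>0$, only finitely many jumps have an interval of length at least $\epsilon$ inside that segment.
\end{lemma}

\begin{proof}
Suppose $h_v$ has two distinct accumulation values $t_1,t_2$ at $z$. Both are related to $z$. By Lemma \ref{lem:parallel} and Proposition \ref{prop:shadow}, some $g\ne1$ preserves $\Fs(z)$, $\Fs(t_1)$ and $\Fs(t_2)$. Let $\alpha,y_1,y_2$ be its fixed points on these leaves, with $g$ positive at $\alpha$. The leaf $H(v)$ crosses two $g$-invariant leaves, so it is not invariant and $t_i\neq y_i$. Since $g^{-n}z\to\alpha$, the sequence $g^{-n}t_i$ is bounded. Hence $g$ is positive at $y_i$, and $\alpha\sim y_i$. The line from $y_1$ to $y_2$ therefore has even length, and $g$ is branching. In particular $z\notin E$.

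Up to the action of $G$, there are finitely many such triples $(\alpha,y_1,y_2)$. Indeed, $\Fu(y_1)$ and $\Fu(y_2)$ are non-separated, so there are finitely many choices of $y_1$. Given $y_1$, the points $\alpha$ and $y_2$ are fixed points of $\Stab(y_1)$ in compact sets.

For distinct points $t_1,t_2$ of an unstable leaf, let $\theta(t_1,t_2)\in\wt M$ be the point of the orbit $t_1$ where the strong unstable distance to $t_2$ equals $1$, in an adapted metric. This map is continuous and equivariant. For a given triple, the pairs with $t_i\in\Fs(y_i)$ are parametrized by an open ray of $\Fs(y_1)$, so their images under $\theta$ are compact modulo $\langle g\rangle$. The pairs at distance at least $\epsilon$ in a compact segment of $H(v)$ have images in a compact set. Hence only finitely many triples, and so finitely many points $z$, give such a pair.

Finally, consider the set of accumulation values at $z$ from one side. It is compact and countable. If it were disconnected, then near $z$ the map $h_v$ would avoid some interval while taking values on both sides of it. By connectedness of $v$, there would be infinitely many points with accumulation values on both sides of this interval, which we have just excluded. So this set is a single point.
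\end{proof}

Connectedness also gives the following intermediate value property.
\begin{itemize}
\item[(IV)] If $h_v$ takes values on both sides of $t$ on a segment, then at some point of the segment $t$ lies in the closed interval between the two one-sided limits.
\end{itemize}

\subsection{The four quadrants at a jump}
Fix a jump $z$ of $h_v$. Let $\alpha\in\Fs(z)$ have stabilizer $\langle g\rangle$, with $g$ positive at $\alpha$. Since $g$ is branching and $a$ is not, $g$ preserves no leaf of $\Es\cup\Eu$, and no image of such a leaf. In particular $z\neq\alpha$. Choose a rectangle $R$ with $\alpha$ and $z$ in its interior. Take $\ell_1,\ell_2\in\Es$ through the interior of $R$, on opposite sides of $\alpha$. Take $u_1=v$ and $u_2\in\Eu$ in the same way.

The limit of $H(g^n\ell_i\cap u_j)$ as $n\to\infty$ is a one-sided limit of $h_{u_j}$. It lies on a $g$-invariant stable leaf, whose fixed point we call $y_{ij}$. As in the proof of Lemma \ref{lem:limits}, $g$ is positive at $y_{ij}$. So
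\[
g^nH(\ell_i)\to\Fs(y_{ij}),\qquad g^{-n}H(u_j)\to\Fu(y_{ij}),
\]
and $H(\ell_i)$ crosses $\Fu(y_{ij})$, at a one-sided limit of $h_{\ell_i}$. By assumption $y_{11}\ne y_{21}$.

\begin{lemma}[No folding]\label{lem:nofold}
We cannot have both $y_{11}=y_{12}$ and $y_{21}=y_{22}$.
\end{lemma}

\begin{proof}
Suppose we do, and write $y_i=y_{i1}=y_{i2}$. Let $W$ be any rectangle or lozenge with $\alpha$ in its interior. For large $n$, the leaves $g^{-n}H(u_1)$ form a monotone sequence in $T^u(W)$. \emph{This sequence exits an end of $T^u(W)$.} For if it had a limit in $T^u(W)$, that leaf would cross $g^NH(\ell_i)$, for large $N$, at a point of $\Fu(y_i)$. It would then be equal to both $\Fu(y_1)$ and $\Fu(y_2)$.

\emph{Step 1: $\alpha$ lies in no $c$-lozenge, for any $c\neq1$.} Suppose $\alpha$ lies in a $c$-lozenge $L$. Then $c$ preserves each end of $T^u(L)$. So $c\Fu(y_1)$ is equal to, or non-separated from, $\Fu(y_1)$, and $c$ normalizes $\langle g\rangle$. Thus $g$ fixes the two distinct points $\alpha$ and $c\alpha$ of $L$. It then fixes $\Fs(\alpha)\cap\Fu(c\alpha)$, contradicting Proposition \ref{prop:facts}(a).

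\emph{Step 2: some $c\neq1$ preserves two unstable leaves that meet $R$ on opposite sides of $\alpha$.} Let $h=h_{\ell_1}$, let $z_0=\ell_1\cap\Fu(\alpha)$, and let $t_0=H(\ell_1)\cap\Fu(y_1)$. Both one-sided limits of $h$ at $z_0$ equal $t_0$. Taking $W=R$ above shows that on $\ell_1\cap R$ the values of $h$ all lie on one side of $t_0$, say above it. By Proposition \ref{prop:shadow}(b), $t_0$ is not a limit at any other point of $\ell_1\cap R$.

Let $I_j\subset\ell_1$ be the segment from $z_0$ to $\ell_1\cap u_j$, and let $t_1=\min_jh(\ell_1\cap u_j)$. For each $t\in(t_0,t_1)$, property (IV) gives points $z_j\in I_j\setminus\{z_0\}$, $j=1,2$, at which $t$ lies between the one-sided limits. We will choose $t$ so that $\Fu(z_1)$ and $\Fu(z_2)$ are the required leaves. Below we consider only jumps in $I_1\cup I_2$.

If some $t\in(t_0,t_1)$ lies in no jump interval, then $z_1\sim t$ and $z_2\sim t$. The backward rays of $z_1$ and $z_2$ are then at finite distance, and Lemma \ref{lem:parallel} applies.

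Otherwise, note that only finitely many jump intervals have length at least $(t_1-t_0)/2$, and their closures avoid $t_0$. Take a point close enough to $t_0$ to avoid these, and a longest jump interval $\sigma$ containing it. Then $\sigma\subset(t_0,t_1)$, and $\sigma$ is maximal under inclusion. It crosses a line of at least two $c$-lozenges, for some $c$. Let $t\in\sigma$ lie on a side shared by two of them, and take the corresponding points $z_j$.

If $t$ is a one-sided limit at $z_j$, then $c$ preserves $\Fu(z_j)$ by Proposition \ref{prop:shadow}(b). If not, $t$ lies in the jump interval at $z_j$. By Lemma \ref{lem:protected} and the maximality of $\sigma$, it cannot lie in one of the open lozenges of that jump. So it lies on one of their sides, and again $c$ preserves $\Fu(z_j)$. This completes Step 2.

The leaf $\Fs(\alpha)$ crosses both leaves from Step 2, with $\alpha$ between the crossings. So $\alpha$ lies in a $c$-lozenge or on an unstable side of one. The first is excluded by Step 1. In the second case $c\in\langle g\rangle$, which is impossible because $\Fu(z_1)$ crosses $\Fs(\alpha)$ away from $\alpha$.
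\end{proof}

The next lemma uses that $\alpha$ has exactly four quadrants. It is the step that fails for the flows of Theorem \ref{thm:example}.

\begin{lemma}\label{lem:inner}
The line from $y_{11}$ to $y_{21}$ consists of exactly two lozenges $L_1,L_2$, where $L_i$ has corner $y_{i1}$. Moreover $y_{i1}\neq y_{i2}$, and the line from $y_{i1}$ to $y_{i2}$ begins with $L_i$. In particular $H(\ell_i)$ passes through $L_i$.
\end{lemma}

\begin{proof}
In the tree $\cT(g)$ of $\orb_\psi$, let $P_j$ be the path from $y_{1j}$ to $y_{2j}$, and $Q_i$ the path from $y_{i1}$ to $y_{i2}$. All four have even length. The path $P_j$ is a line crossed by $H(u_j)$, so its consecutive lozenges share stable sides. The path $Q_i$ is a line crossed by $H(\ell_i)$, so its consecutive lozenges share unstable sides. Two lines of different kinds have at most one edge in common. The four paths form a loop in a tree, so $P_1\subset Q_1\cup P_2\cup Q_2$.

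If $P_2$ shares an edge with $P_1$, then all four points lie on one line of the first kind. Each $Q_i$ then has length at most one, hence zero, contradicting Lemma \ref{lem:nofold}. So $P_1\subset Q_1\cup Q_2$. It follows that $P_1$ has two edges, one in each $Q_i$. Since $Q_i$ starts at $y_{i1}$, that edge is $L_i$ and is the first edge of $Q_i$.
\end{proof}

\begin{proposition}[Jumps are filled in]\label{prop:filled}
For $i=1,2$, there is an open segment of $v$ whose image under $h_v$ lies in $H(v)\cap L_i$ and accumulates on both ends of it.
\end{proposition}

\begin{proof}
Let $\rho$ be the ray of $\Fu(\alpha)$ crossed by $\ell_i$, and $r$ the ray of $\Fs(\alpha)$ containing $z$. The lozenge $L_i$ does not depend on the choice of $\ell_i$, and it is $g$-invariant. So Lemma \ref{lem:inner} shows that $H(\ell)$ passes through $L_i$ for every $\ell\in\Es$ crossing $\rho$. The same lemma shows that $h_{\ell_i}$ has a jump, whose lozenge on the side of $r$ is $L_i$. Exchanging stable and unstable, we see that $H(u)$ passes through $L_i$ for every $u\in\Eu$ crossing $r$.

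We claim that $v$ crosses every stable leaf through $\rho$. If not, let $m$ be the first leaf along $\rho$ that misses $v$, and let $w$ be the first unstable leaf along $r$ that misses $m$. Choose $m_n\in\Es$ and $w_n\in\Eu$ tending to $m$ and $w$ from the side of $\alpha$. Then $m_n$ crosses $w_n$ and $w$, and $w_n$ crosses $m$. Any accumulation point of $m_n\cap w_n$ would therefore lie on both $m$ and $w$. So $m_n\cap w_n\to\infty$.

Any accumulation point of $H(m_n\cap w_1)$ is related to $m\cap w_1$. Since $m$ is not $g$-invariant, Proposition \ref{prop:shadow}(b) shows that the leaves $H(m_n)$ do not accumulate on a side of $L_i$. Likewise the leaves $H(w_n)$ do not. So $H(m_n\cap w_n)$ stays in a compact subset of $L_i$. This contradicts Proposition \ref{prop:shadow}(a) and proves the claim.

The stable leaves through $\rho\setminus\{\alpha\}$ thus cut out an open segment of $v$ that is mapped into $L_i$. Its image contains the points $H(v)\cap g^nH(\ell_i)$, $n\in\Z$, and these accumulate on both ends of $H(v)\cap L_i$.
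\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The equivalence of (3) and (4) is \cite[Theorem 1.1]{BFeM}, and (3) trivially implies (2).

\subsection*{(2) implies (1)}
The lift of $\phi$ to the cover associated with $G_\psi$ is transitive and has the same entropy. By Bowen's estimate (M1), which holds for every transitive Anosov flow, its number of orbits of period at most $T$ is comparable to $e^{hT}/T$. These project, at most four to one, to orbits of $\phi$ traversed once or twice. Only $O(e^{hT/2})$ are traversed twice. So a positive proportion of the orbits of $\phi$ have class in $G_\psi$, and by (2) these are shared.

\subsection*{(1) implies (3)}
If either flow is a suspension, then $\pi_1(M)$ is solvable and both are suspensions \cite{Pla}. Both sets $\cP(\phi)$ and $\cP(\psi)$ then consist of the elements that are nonzero in $H_1(M;\R)$. Otherwise, by Lemma \ref{lem:roots}, it suffices to prove equality in the finite cover of Section \ref{sec:match}.

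We first show that the closure of the image of each $h_v$ is connected. If not, there is an open interval $\gamma\subset H(v)$ disjoint from the image, with values of $h_v$ on both sides. By (IV), $\gamma$ lies in a jump interval. By Proposition \ref{prop:filled}, the point between the two lozenges of this jump is in the closure of the image, so $\gamma$ lies in one of the lozenges. Applying (IV) to the segment given by that proposition, we find a jump interval that contains $\gamma$ and lies in this lozenge. Repeating the argument produces an infinite strictly decreasing sequence of jump intervals containing $\gamma$. This contradicts Lemma \ref{lem:limits}.

Now take $v=\Fu(x)$. The closure of the image of $h_v$ is a nondegenerate $a$-invariant interval containing $x'$, so it contains a ray of $\Fu(x')$. Symmetrically, the closure of $H(E)$ contains a ray of $\Fs(x')$.

Let $\Lambda\subset M$ be the compact $\psi$-invariant set corresponding to the closure of $H(E)$. It is contained in a basic set, because $H(E)$ consists of orbits homoclinic to the periodic orbit given by $x'$. An unstable half-leaf contains arbitrarily large discs, so $\Lambda$ contains a complete unstable leaf. Likewise it contains a complete stable leaf. The basic set is therefore both an attractor and a repeller, and so $\psi$ is transitive. The unstable leaves of $\psi$ are then dense, which gives $\Lambda=M$.

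By Proposition \ref{prop:shadow}(a), every point of either orbit space is now related to a point of the other. By Proposition \ref{prop:shadow}(b), related points have the same stabilizer. Hence $\cP(\phi)=\cP(\psi)$. \qed

\section{Sharpness of the hypotheses}\label{sec:examples}

\subsection{Splitting a singular orbit: proof of Theorem \ref{thm:example}}
We use the totally periodic flows of Barbot and Fenley \cite[Section 8]{BaF13}. The input is a fatgraph $X$ in an oriented surface $S$, all of whose vertices have even valence at least four. The boundary components of $S$ are labeled incoming or outgoing, each runs along an even number of edges, and each edge has one side of each kind.

When $X$ is bipartite, the construction gives a flow on $S\times S^1$. A vertex of valence $2p$ gives a vertical periodic orbit with $p$ prongs. Every other orbit is either asymptotic to a vertical one, or crosses one edge of $X$ from its incoming side to its outgoing side. Glue the outgoing tori to the incoming tori by linear maps that do not match the fibers. For a large shearing parameter, the result is a pseudo-Anosov flow, which is Anosov if all valences are four. It is transitive if the directed graph whose vertices are the tori and whose edges are those of $X$ is strongly connected \cite{BaF15}.

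Let $X_\psi$ be the unit square grid on $\R^2/4\Z^2$. Let $S$ be obtained by removing a disc from each of the sixteen squares, labeled incoming and outgoing as on a chessboard. Let $X_\phi\subset S$ be obtained from $X_\psi$ by collapsing the four edges at the origin. This creates one vertex of valence $12$ and turns four squares into bigons. Both graphs are bipartite and satisfy the conditions above.

The vertical edges with odd first coordinate belong to both graphs. They group the squares into eight pairs $(F_i^{\rm in},F_i^{\rm out})$, $i\in\Z/8$. Glue the torus over $F_i^{\rm out}$ to the torus over $F_{i+1}^{\rm in}$, using the same isotopy classes of gluing maps for both graphs. Both directed graphs then contain a cycle through all their vertices. We obtain two transitive flows on the same graph manifold: an Anosov flow $\psi$, and a pseudo-Anosov flow $\phi$ with one singular orbit, which has six prongs.

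The vertical orbits of both flows represent the fiber or its inverse. Any other periodic orbit of $\phi$, with class $g$, lifts to an orbit that crosses a $g$-invariant sequence $(Z_n)$ of lifted tori. Consecutive tori in this sequence correspond to the two sides of an edge of $\wt X_\phi$, hence of an edge of $\wt X_\psi$. So there is an orbit of $\psi$ from $Z_n$ to $Z_{n+1}$ for each $n$. The tori are scalloped, and for scalloped tori the existence of a connecting orbit is a transitive relation \cite[Lemma 6.2]{BFeM}. Thus an orbit of $\psi$ goes from $Z_0$ to $gZ_0$. As in the proof of \cite[Proposition 6.1]{BFeM}, this gives $g\in\cP(\psi)$. Therefore $\cP(\phi)\subset\cP(\psi)$.

Since $\psi$ is transitive, it has a periodic orbit crossing one of the four collapsed edges. Let $g$ be its class. The axis of $g$ in the tree dual to the lifted tori passes consecutively through the two sides of a lift of this edge. An orbit of $\phi$ crosses each lifted torus at most once, so one fixed by $g$ would have to follow this axis. But distinct edges of $\wt X_\psi$ have distinct pairs of sides, so no edge of $\wt X_\phi$ has these two sides. Hence $g\notin\cP(\phi)$. \qed

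\subsection{The density condition}

\begin{example}\label{ex:twist}
Let $\phi$ be the geodesic flow of a closed hyperbolic surface $S$. Let $c$ be a two-sided simple closed geodesic that is crossed exactly once by some two-sided closed geodesic. Let $\psi$ be the image of $\phi$ under a Dehn twist in the fiber direction along the torus over $c$; such twists are also considered in \cite{BM24}. The stable leaf space of either flow is a line, on which the fiber acts as a translation. If a periodic element preserves the orientation of this line, its product with a nontrivial power of the fiber is not periodic. Hence $\cP(\phi)\neq\cP(\psi)$.

If $S$ is orientable, the shared orbits are exactly those with zero algebraic intersection with $c$. Their proportion among the orbits of period at most $T$ is comparable to $T^{-1/2}$ \cite{KS}. So in Theorem \ref{thm:main} the density cannot be required to decay exponentially.

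If $S$ is nonorientable, every loop that projects to a one-sided loop reverses the orientation of both leaf spaces. It therefore fixes a leaf for each flow, and is periodic for both. Half of the orbits of $\phi$ are of this kind, by the Chebotarev theorem for closed orbits \cite{PP}. So condition (1) would not imply (3) if orbits outside $G_\psi$ were counted.
\end{example}

\end{document}
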